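# Every Locally Optimal Lattice Is Good for the Gaussian Channel

Claude

*Autonomous unpublished manuscript*

**Abstract.** Lattices that reach the limits of the Gaussian channel without power constraints have so far been obtained by averaging over an ensemble or by special constructions. We show that local optimality is enough. Consider an $n$-dimensional lattice whose maximum likelihood error probability cannot be reduced by a small deformation that preserves its density. When the normalized log density is fixed between its critical value and capacity, the error probability of every such lattice is within a factor $e^{O(\log^6 n)}$ of the sphere bound. When the error probability is fixed, the normalized log density of every such lattice is within $O(\log^7 n/n)$ of the best possible value. Thus all local optima achieve the capacity, the error exponent above the critical density, and the dispersion. The proof rests on an exact formula for the Laplacian of the error probability on the space of lattices, and on a family of inequalities linking the Voronoi faces of consecutive dimensions.

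## I. Introduction

In Poltyrev's model [1], a point of an infinite constellation (IC) in $\mathbb R^n$ is observed in white Gaussian noise of variance $\sigma^2$ per dimension. The role of the rate is played by the normalized log density (NLD) $\delta$, and the capacity is $\delta^*=\frac12\log\frac1{2\pi e\sigma^2}$. Ingber, Zamir and Feder [2] determined the best error probability up to a constant factor for $\delta_{cr}<\delta<\delta^*$, where $\delta_{cr}=\delta^*-\frac12\log2$. They also showed that the dispersion of the model is $\frac12$.

Their achievability proofs use the Minkowski–Hlawka theorem. It guarantees that a good lattice exists, but it gives no way to recognize one. The obvious way to search is to perturb a generator matrix for as long as the performance improves. For sphere packing this can fail badly. The root lattice $A_n$ is a local optimum in every dimension [3], although its packing density is smaller than the best by a factor $n^{\Omega(n)}$.

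We prove that no such traps exist for the error probability above the critical NLD. Call a lattice *locally optimal* at noise level $\sigma^2$ if no nearby lattice of the same density has a smaller error probability. The results are as follows.

### A. Fixed NLD

Let $P_e^{SB}(n,\delta)$ be the sphere bound, which is a lower bound on the error probability of every IC with NLD $\delta$ [2].

**Theorem 1.** *For every $\eta>0$ there is a constant $C$ such that, for all large $n$, every locally optimal lattice $\Lambda\subset\mathbb R^n$ with NLD $\delta$ satisfies*
$$P_e(\Lambda)\le e^{C\log^6n}\,P_e^{SB}\big(n,\max\{\delta,\delta_{cr}+\eta\}\big).$$

At any fixed $\delta<\delta^*$, the error probability of every local optimum therefore vanishes exponentially. For $\delta>\delta_{cr}$ it does so with the optimal exponent, and no IC, lattice or not, is better by more than a quasi-polynomial factor.

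### B. Fixed Error Probability

**Theorem 2.** *Fix $0<\varepsilon<1$. Every locally optimal lattice $\Lambda\subset\mathbb R^n$ with $P_e(\Lambda)=\varepsilon$ has NLD*
$$\delta=\delta^*-\sqrt{\frac1{2n}}\,Q^{-1}(\varepsilon)+O\!\left(\frac{\log^7n}{n}\right),$$
*where the implied constant depends only on $\varepsilon$.*

Here $Q$ is the standard Gaussian tail function. The first two terms are those of the best IC [2].

### C. Outline of the Proof

A point on the boundary of the Voronoi cell has two nearest lattice points. Let $q$ be the cosine of the angle between the directions to them. We show that at a local optimum a weighted mean of $q$ is negative.

We then transport this information to Voronoi faces of high codimension, where many lattice points are tied. There it says that the directions to the tied points nearly cancel. From this we build a probability density on $\mathbb R^n/\Lambda$ that has small Fisher information and is located about as far from $\Lambda$ as the decoding errors are. Such a density must be spread over the torus. This forces the errors to occur near the effective radius, as they do in the sphere bound.

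Section II fixes notation and Section III reviews earlier work. Section IV derives the conditions for local optimality, and Section V proves the inequalities for Voronoi faces. Theorems 1 and 2 are proved in Sections VI and VII. Section VIII treats the volume-to-noise ratio, and Section IX concludes.

## II. Definitions

### A. Notation

Let $\Lambda$ be a lattice with Voronoi cell $\mathcal V$, dual $\Lambda^*$ and minimum distance $\lambda_1(\Lambda)$. Its NLD is $\delta=-\frac1n\log\det\Lambda$. Its effective radius is defined by $V_nr_{\rm eff}^n=\det\Lambda$, where $V_n$ is the volume of the unit ball. By Stirling's formula,
$$r_{\rm eff}^2=n\sigma^2e^{2(\delta^*-\delta)}\big(1+O(\log n/n)\big).\tag{1}$$

Unless stated otherwise we scale so that $\sigma=1$. The noise $Z$ has density $\varphi$, and $P_c=1-P_e=\Pr\{Z\in\mathcal V\}$. Let $f$ be the density of $\|Z\|^2$ and let $\bar F(a)=\Pr\{\|Z\|^2>a\}$, so that $P_e^{SB}=\bar F(r_{\rm eff}^2)$. We use
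$$f(a+x)\ge e^{-x/2}f(a)\quad(x\ge0),\qquad \bar F(a)\ge2f(a).\tag{2}$$

The letters $c,C$ denote positive constants that may change from line to line. They depend only on the fixed parameters $\eta,\kappa,\varepsilon$. The dimension $n$ is always assumed large.

### B. Measures on the Boundary of the Cell

Let $F_\lambda$ be the facet of $\mathcal V$ that lies in the bisector of $0$ and $\lambda\in\Lambda$. For $u\in F_\lambda$ put
$$u'=u-\lambda,\qquad \ell=\|\lambda\|,\qquad a=\|u\|^2=\|u'\|^2,\qquad q=\frac{\langle u,u'\rangle}{a}=1-\frac{\ell^2}{2a}.$$
We use three probability measures on $\partial\mathcal V$.

- The *cone measure* $\nu_1$ has density $\ell/(2n\det\Lambda)$ with respect to surface area. Its expectation is $\mathbb E_1$.
- The *angular measure* $\Pr_\theta$ is the law of the boundary point in a uniformly random direction. It equals $(r_{\rm eff}^2/a)^{n/2}\nu_1$, and $P_e=\mathbb E_\theta\bar F(a)$.
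- The *Gaussian boundary measure* $\Pr_\partial$ is proportional to $e^{-a/2}\nu_1$.

With $m(a)=2af(a)$ we have
$$d\Pr\nolimits_\partial=\frac{m(a)}{M}\,d\Pr\nolimits_\theta,\qquad M=\mathbb E_\theta m(a)=\sum_\lambda\frac\ell2\int_{F_\lambda}\varphi .\tag{3}$$
The function $m$ increases on $[0,n]$, decreases afterwards, and is at most $C\sqrt n$.

### C. Local Optimality

A lattice is *locally optimal* if $P_e(B\Lambda)\ge P_e(\Lambda)$ for all $B\in SL_n(\mathbb R)$ near the identity. Since $P_c\le\lambda_1(\Lambda)$, Mahler's compactness theorem shows that such lattices exist at every density.

We need less than this. For a symmetric traceless matrix $A$ let $p_A(t)=P_c(e^{tA/2}\Lambda)$. Call $\Lambda$ *weakly optimal* if
$$p_A'(0)=0\ \text{ for all }A,\qquad\text{and}\qquad \sum_Ap_A''(0)\le0 .$$
The sum runs over an orthonormal basis of the symmetric traceless matrices, so it is a Laplacian. Both theorems are proved for all weakly optimal lattices.

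## III. Previous Results

### A. Good Lattices and Locally Optimal Lattices

Good lattices for this channel are known from random ensembles [1], [2], [4] and from constructions such as polar lattices [5].

Most work on local optimality has concerned first-order conditions. Optimal lattice quantizers have white error [6], and so do locally optimal ones [7]. Gradient descent has been used to search for good lattice quantizers [8].

The closest work is that of Regev and Stephens-Davidowitz [9]. They computed the first variation of the Gaussian measure of the Voronoi cell. Using Bobkov's work [10], they showed that a critical lattice has $P_c\ge2/3$ when the noise variance is below the capacity threshold by a factor of order $\log^2n$. First-order conditions cannot give capacity, because $\mathbb Z^n$ is critical at every noise level.

The use of the Laplacian to constrain extremal lattices appears, for zeta and theta functions, in [11] and [9]. Those functions are sums over lattice vectors, whereas $P_e$ is not.

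### B. Tools

We use the following published results.

- **(T1)** Let $\mathcal K$ be a symmetric convex body. If $Z$ conditioned on $\mathcal K$ has scalar covariance, then $\Pr\{Z\in\mathcal K\}\ge\Pr\{Z\in B\mathcal K\}$ for all $B\in SL_n(\mathbb R)$ ([10], based on [12]). Also, for any symmetric convex body $\mathcal K$, some such image $B\mathcal K$ contains an $e^{-Cn}$ fraction of the centered ball of equal volume [13].
- **(T2)** For the standard Gaussian measure, or this measure conditioned on a ball, a set of measure $p$ has boundary measure at least $c\min\{p,1-p\}$ [14].
- **(T3)** The covering radius of $\Lambda$ is at most $n/(2\lambda_1(\Lambda^*))$ [15].
- **(T4)** (Reverse Minkowski theorem [9].) Let $t_n=10(\log n+2)$. If every sublattice of $L\subset\mathbb R^n$ has determinant at least $1$, then $\sum_{y\in L}e^{-\pi t_n^2\|y\|^2}\le3/2$.
- **(T5)** The *primitive* lattices, whose Delaunay cells are all simplices, are dense among the lattices of a given determinant [3].

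## IV. Conditions for Local Optimality

### A. The First and Second Variations

**Lemma 1.** *Let $A$ be symmetric and traceless. Put $\alpha=u^TAu$, $\alpha'=u'^TAu'$ and $\alpha_\times=u^TAu'$. For every lattice,*
$$p_A'(0)=-\frac12\int_{\mathcal V}\alpha\varphi=\frac M2\,\mathbb E_\partial\frac{\lambda^TA\lambda}{\ell^2},\qquad 
p_A''(0)=\frac M4\,\mathbb E_\partial\frac{\alpha_\times(\alpha+\alpha')-2\alpha\alpha'}{\ell^2},$$
*and*
$$\sum_Ap_A''(0)=\frac M4\,\mathbb E_\partial\Big[a\Big(q+\frac1n\Big)\Big].\tag{4}$$

*Proof.* Appendix A. ∎

For a weakly optimal lattice, therefore, $Z$ conditioned on $\mathcal V$ has scalar covariance, and
$$\mathbb E_\partial\frac{\lambda\lambda^T}{\ell^2}=\frac1nI_n,\qquad \mathbb E_\partial[aq]\le-\frac1n\,\mathbb E_\partial[a].\tag{5}$$

### B. Preliminary Bounds

Fix $0<\eta\le1/16$. We will bound $P_e$ in terms of $\bar F(b)$ for a number $b\le r_{\rm eff}^2$, and there is nothing to prove if $P_e<\bar F(b)$. So we assume
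$$\Lambda\text{ is weakly optimal},\qquad \tfrac n2\le b\le\min\{r_{\rm eff}^2,(2-8\eta)n\},\qquad P_e\ge\bar F(b).\tag{H}$$
Put $a_1=(2-4\eta)n$ and
$$g_0(a)=\begin{cases}e^{-a/2},&a\le a_1,\\ e^{-a_1/2}(a_1/a)^{a_1/2},&a>a_1.\end{cases}$$

**Lemma 2.** *Under (H) the following hold.*

1. *$P_c\ge e^{-Cn}$ and $\lambda_1(\Lambda)\ge c$.*
2. *$\Pr_\partial\{a\ge\tau\}\le Cm(\tau)/P_e$ for all $\tau\ge n$. Moreover, $\Pr_\partial\{a\notin[c_1n,a_1]\}\le e^{-cn}$ for some constant $c_1>0$.*
3. *$\lambda_1(\Lambda^*)\ge1/\sqrt{8n}$.*
4. *$\mathbb E_1[ag_0;\,a>a_1]\le e^{-cn}\,\mathbb E_1[e^{-a/2}]$ and $\mathbb E_1[ag_0q]\le0$.*

*Proof.* (1) The cell contains a scaled copy of itself with the volume of a ball of radius $\sqrt b$. By (T1),
$$P_c\ge e^{-Cn}V_nb^{n/2}(2\pi)^{-n/2}e^{-b/2}\ge e^{-Cn}.$$
So the noise conditioned on $\mathcal V$ has density at most $e^{Cn}$ and entropy at least $-Cn$. Its covariance is $v_0I_n$, and hence $v_0\ge c$. Since $\mathcal V$ lies in a slab of half-width $\lambda_1/2$, we have $\lambda_1^2\ge4v_0$.

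(2) By (3), part 1 and (T2), $M\ge cP_cP_e$. For $\tau\ge n$ we have $\Pr_\theta\{a\ge\tau\}\le2P_c$, because $\Pr\{\|Z\|^2\le n\}\ge\frac12$. The first claim now follows from (3).

Since $P_e\ge2f((2-8\eta)n)$, the ratio $m(a_1)/P_e$ is exponentially small. Finally, $M\ge e^{-Cn}$ gives $\Pr_\partial\{a\le c_1n\}\le m(c_1n)/M\le e^{-n}$ for small $c_1$.

(3) Let $w\in\Lambda^*\setminus\{0\}$. If $\langle\lambda,w\rangle\ne0$, then $\ell\ge1/\|w\|$, and so $a\ge1/(4\|w\|^2)$. By (5),
$$\frac1n=\mathbb E_\partial\frac{\langle\lambda,w\rangle^2}{\ell^2\|w\|^2}\le\Pr\nolimits_\partial\Big\{a\ge\frac1{4\|w\|^2}\Big\}.$$
Part 2 then forces $1/(4\|w\|^2)\le2n$.

(4) The function $a^{n/2+1}g_0(a)$ decreases for $a\ge a_1$. Passing to the angular measure,
$$\frac{\mathbb E_1[ag_0;\,a>a_1]}{\mathbb E_1[e^{-a/2}]}\le\frac{a_1m(a_1)\Pr_\theta\{a>a_1\}}{M}\le\frac{Ca_1m(a_1)}{P_e}\le e^{-cn}.$$
We have $g_0\ge e^{-a/2}$, $q\le1$ and $a\ge\lambda_1^2/4\ge c$. So (5) gives
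$$\mathbb E_1[ag_0q]\le(-c/n+e^{-cn})\,\mathbb E_1[e^{-a/2}]\le0 .\qquad∎$$

## V. Inequalities for the Voronoi Faces

The results of this section do not assume any optimality.

### A. A Flux Identity

Let $\Lambda$ be primitive. Each Delaunay $k$-simplex $S$ has a dual Voronoi face $S^*$ of dimension $n-k$. Their affine hulls are orthogonal and meet at the circumcenter $o$ of $S$.

Let $\nu_k$ be the measure on pairs $(S,x)$, with $x\in S^*$ and $S$ taken modulo $\Lambda$, given by
$$d\nu_k=\frac{\operatorname{vol}_k(S)\,dx}{\binom nk\det\Lambda}.$$
We write $\mathbb E_k$ for integration against $\nu_k$. For $k\ge1$, let $v_0,\dots,v_k$ be the vertices of $S$ and $\bar v$ their centroid, and define
$$a=\|x-v_i\|^2,\qquad q=\frac{\sum_{i\ne j}\langle x-v_i,x-v_j\rangle}{k(k+1)\,a},\qquad d=\frac{\|x-o\|^2}a,\qquad D=\frac{\|\bar v-o\|^2}a.$$
For $k=1$ these agree with the definitions of Section II, and $D=0$. Computing $\|x-\bar v\|^2$ in two ways gives
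$$d+D=\frac{1+kq}{k+1}.\tag{6}$$
In particular, $q\ge-1/k$. Put $\gamma_1=0$, and $\gamma_k=\frac{2(k+1)}{k(k-1)}$ for $k\ge2$.

**Lemma 3.** *Let $1\le k<n$, let $G(a)$ be locally Lipschitz, and put $N=-2aG'/(n-k)$. Then*
$$\mathbb E_k[G-Nd]=\mathbb E_{k+1}[G],\tag{7}$$
$$\mathbb E_k[a(1-q)(G-Nd)]=\mathbb E_{k+1}[aG\,(1-q-\gamma_{k+1}D)].\tag{8}$$

*Proof.* Appendix B. ∎

By (7), each $\nu_k$ is a probability measure, and
$$\mathbb E_k[G]\le\mathbb E_1[G]\quad\text{for nonincreasing }G.\tag{9}$$

### B. The Basic Inequality

Call a positive function $g$ on $(0,\infty)$ *admissible* if $g$ is nonincreasing and $a^{(1-\eta)n}g(a)$ is nondecreasing. The function $g_0$ is admissible.

Given an admissible $g$, set $G_1=g$. For $1\le k\le\eta n/2$ define
$$G_{k+1}(a)=\frac{p_k}{1+\epsilon_k}\int_0^1G_k(as)s^{p_k-1}ds,$$
where
$$\epsilon_k=\frac{2k}{(k+1)(n-k)},\qquad p_k=\frac{(1+\epsilon_k)(n-k)(k+1)}2\ge n .$$
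Each $G_k$ is admissible. If $-g'\le g$, then also $-G_k'\le G_k$.

With $N_k=-2aG_{k+1}'/(n-k)$, integration by parts gives
$$G_k=(1+\epsilon_k)G_{k+1}-\frac{N_k}{k+1}.\tag{10}$$
Admissibility gives $0\le N_k\le(2-\eta)G_{k+1}$. Hence
$$\frac{G_k}{1+4/n}\le G_{k+1}\le\frac{k+1}{k-1+\eta}\,G_k .\tag{11}$$
It follows that $G_k\le Ck^2g$, and that $c\le G_k/G_K\le C$ for $K\le k\le3K$.

Define
$$\Phi_k(\beta)=\mathbb E_k\big[aG_k(\beta-q-\gamma_kD)\big].$$

**Lemma 4.** *For $1\le k\le\eta n/2$,*
$$\Phi_{k+1}(\beta)\ge\Phi_k\big(\beta-L_k(\beta)\big),\qquad L_k(\beta)=h_k\beta^2+C\Big(\frac1{nk}+\frac{|\beta|}n\Big),$$
*where $h_1=C$ and $h_k=\frac k{2(k-1)}$ for $k\ge2$. For $k=1$, the term $\frac14\mathbb E_1[aN_1q^2]$ may be added to the right side.*

*Proof.* Write $G=G_{k+1}$ and $N=N_k$. Apply (7) to the function $(\beta-1)aG$ and add (8). This gives
$$\Phi_{k+1}(\beta)=\mathbb E_k\Big[a\Big\{(\beta-q)(G-Nd)-\frac{2(1-\beta)}{n-k}Gd\Big\}\Big].$$
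By (6), $0\le d\le\frac{1+kq}{k+1}\le1$. Therefore
$$-\frac{2(1-\beta)}{n-k}\,d\ \ge\ \epsilon_k(\beta-q)-\frac2{(k+1)(n-k)}-\frac{4|\beta|}{n-k}.$$
Put $\xi=d-\frac1{k+1}$. By (10) and (11), the expression in braces is at least
$$(\beta-q)G_k+(q-\beta)N\xi-C\Big(\frac1{nk}+\frac{|\beta|}n\Big)G_k .$$
It remains to bound the middle term.

Let $k\ge2$. By (6) we have $q=\frac{k+1}k(\xi+D)$, and also $\xi\ge-\frac1{k+1}$. So
$$(q-\beta)\xi=\frac{k+1}k\xi^2-\beta\xi+\frac{k+1}k\xi D\ \ge\ -\frac{k\beta^2}{4(k+1)}-\frac Dk .$$
Since $0\le N\le\frac{2(k+1)}{k-1}G_k$, we obtain $(q-\beta)N\xi\ge-(h_k\beta^2+\gamma_kD)G_k$.

For $k=1$ we have $\xi=q/2$. Then $(q-\beta)N\xi\ge\frac14N(q^2-\beta^2)$, and $N\le CG_1$. ∎

The critical NLD enters through the bound $N_k\le(2-\eta)G_{k+1}$. For the Gaussian weight $e^{-a/2}$, this bound requires $a$ to stay below $2n$, which is the squared effective radius at $\delta_{cr}$ up to lower-order terms.

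### C. Positivity of the Mean Cosine

The first consequence resembles Talagrand's positivity principle for overlaps in spin glasses [16].

**Proposition 5.** *For every lattice and every admissible $g$,*
$$\mathbb E_1[agq]\ \ge\ \frac14\mathbb E_1[aN_1q^2]-C\,\frac{\log n}n\,\mathbb E_1[ag].$$

*Proof.* Both sides are continuous in $\Lambda$, so by (T5) we may assume that $\Lambda$ is primitive.

Let $K=\lfloor c_2n/\log n\rfloor$ with $c_2$ small. Put $\beta_K=-1/K$ and $\beta_k=\beta_{k+1}-L_k(\beta_{k+1})$ for $k<K$. All $\beta_k$ are at most $-1/K$, so
$$\frac1{|\beta_{k+1}|}-\frac1{|\beta_k|}\le\frac{L_k(\beta_{k+1})}{\beta_{k+1}^2}\le h_k+C\Big(\frac{K^2}{nk}+\frac Kn\Big).$$
The sum of the right side over $k<K$ is at most $K/2+C\log K+CK^2(\log K)/n\le3K/4$. Hence $\beta_1\ge-4/K$.

Since $q\ge-1/K$ under $\nu_K$, we have $\Phi_K(\beta_K)\le0$. Lemma 4 now gives $\Phi_1(\beta_1)+\frac14\mathbb E_1[aN_1q^2]\le0$, which implies the claim. ∎

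### D. A Small Mean Cosine Forces a Large Radius

We need an entropy inequality on the torus. Below, $\psi^2$ is a probability density with respect to Lebesgue measure.

**Lemma 6.** *Suppose $\lambda_1(\Lambda^*)\ge1/n$. Let $\psi$ be Lipschitz on $\mathbb R^n/\Lambda$, and let $X$ have density $\psi^2$. Suppose that $4\int\|\nabla\psi\|^2\le I$ with $I\ge1$, and that $\mathbb E\operatorname{dist}(X,\Lambda)^2\le nv$ with $v\le3$. Then*
$$\log\det\Lambda\le\frac n2\log(2\pi ev)+CI\log^5n .$$

*Proof.* Appendix C. ∎

**Proposition 7.** *Suppose $\lambda_1(\Lambda)\ge c$, $\lambda_1(\Lambda^*)\ge1/\sqrt{8n}$ and $n/2\le b\le\min\{r_{\rm eff}^2,2n\}$. Let $g$ be admissible with $-g'\le g$. Let $C_1\frac{\log n}n\le\beta\le n^{-1/2}$, where $C_1$ is a sufficiently large constant. If $\mathbb E_1[agq]\le\beta\,\mathbb E_1[ag]$, then*
$$\mathbb E_1[g]\le n^C\,\mathbb E_1\big[g(\max\{a,\tau\})\big],\qquad\tau=b-C_2n\beta\log^5n,$$
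*for a constant $C_2$.*

*Proof.* By (T5) and continuity, it suffices to treat primitive lattices with
$$\lambda_1(\Lambda)\ge c,\qquad\lambda_1(\Lambda^*)\ge1/n,\qquad\mathbb E_1[agq]\le\tfrac32\beta\,\mathbb E_1[ag].$$
By (T3), $c\le a\le n^4$ under every $\nu_k$ with $k\ge1$.

*Step 1: passing to codimension about $1/\beta$.* Let $K=\lfloor1/(48\beta)\rfloor$ and $H_k=\mathbb E_k[aG_k]$. We have
$$\sum_{j<3K}L_j(4\beta)\le16\beta^2(3K+C)+C\,\frac{\log n}n\le2\beta .$$
For $k\le3K$, iterating Lemma 4 therefore gives
$$\mathbb E_k[aG_k(4\beta-q)]\ge\Phi_k(4\beta)\ge\Phi_1(2\beta)\ge\tfrac12\beta H_1 .$$
Since $q\ge-1/k$, it follows that for $K\le k\le3K$,
$$H_k\ge cH_1\ge c\,\mathbb E_1[g],\qquad \mathbb E_k\Big[aG_k\,\frac{2+kq}{k+2}\Big]\le C\beta H_k .\tag{12}$$

*Step 2: a function on the torus.* Put $t=2K/n$, so that $c/\sqrt n\le t\le\frac12$. We use Edelsbrunner's mixed complex [17].

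Let $\chi(x)=\max_{\lambda\in\Lambda}(\langle x,\lambda\rangle-\|\lambda\|^2/2)$. The subdifferential of $\chi$ on the relative interior of $S^*$ is $S$. For $p\in\mathbb R^n$, minimize the strongly convex function $\frac{1-t}2\|x\|^2+t\chi(x)-\langle p,x\rangle$. The optimality condition yields a unique representation
$$p=(1-t)x+ty,\qquad x\in S^*,\quad y\in S,$$
and $x,y$ are Lipschitz functions of $p$.

The cells $(1-t)S^*+tS$ tile space. If $p$ is uniform on the torus, then $k=\dim S$ has the binomial law $\pi_k=\binom nkt^k(1-t)^{n-k}$. Given $k$, the pair $(S,x)$ has law $\nu_k$, and $y$ is uniform in $S$.

Let $y_i$ be the barycentric coordinates of $y$, and let $a=\operatorname{dist}(x,\Lambda)^2$. Set
$$\omega=\sum_iy_i\|y-v_i\|^2=a-\|x-y\|^2,\qquad\rho=\frac{\|x-y\|^2}a,$$
$$\psi(p)=\sqrt{aG_K(a)}\,(1-\rho)=\omega\sqrt{G_K(a)/a}.$$
On the cells with $k=0$ we have $\omega=0$, and we set $\psi=0$ there. Thus $\psi$ is Lipschitz and periodic. Also
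$$\operatorname{dist}(p,\Lambda)^2\le\sum_iy_i\|p-v_i\|^2=(1-t)^2\|x-y\|^2+\omega\le a.\tag{13}$$
We have $\omega=\sum_{i<j}y_iy_j\|v_i-v_j\|^2$ and $\mathbb E[y_iy_j]=\frac1{(k+1)(k+2)}$ for $i\ne j$. So the mean of $\rho$ over $y$ is $\frac{2+kq}{k+2}$.

*Step 3: Fisher information.* Inside a cell,
$$\nabla a=\frac{2(x-o)}{1-t},\qquad\nabla\omega=-\frac{2(y-o)}t,\qquad\|x-o\|^2+\|y-o\|^2=a\rho .$$
We have $a(G_K'/G_K)^2\le n$, by admissibility and $-G_K'\le G_K$. Together with $a\ge c$ and $t^2\ge c/n$, this gives
$$\|\nabla\psi\|^2\le Cn\cdot aG_K\,\rho .$$

Let $H=\sum_{k=K}^{3K}\pi_kH_k$, so that $H\ge c\,\mathbb E_1[g]$. We have $(1-\rho)^2\ge1-2\rho$. By (11) and (12), the mean of $\psi^2$ over the torus is therefore at least $cH$, and the cells with $K\le k\le3K$ contribute at most $Cn\beta H$ to the mean of $\|\nabla\psi\|^2$.

The remaining cells have total probability at most $e^{-cK}\le e^{-c\sqrt n}$. By (9), $\mathbb E_k[aG_K]\le n^C\mathbb E_1[g]$ for every $k\ge1$, so their contribution is negligible. The probability density proportional to $\psi^2$ thus has Fisher information at most $Cn\beta$.

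*Step 4: conclusion.* Let $nv$ be the mean of $a$ under this density. We claim that $nv\ge\tau+1$. This is clear if $v>3$. Otherwise, apply Lemma 6 with (13), and use $\log\det\Lambda\ge\frac n2\log(2\pi eb/n)-\log n$. This gives $\log\frac b{nv}\le C\beta\log^5n$, and the claim follows for large $C_2$.

Since $a\le n^4$, the event $\{a\ge\tau\}$ has probability at least $n^{-4}$ under this density. Using (9) once more,
$$c\,n^{-4}\,\mathbb E_1[g]\le\max_{k\ge1}\mathbb E_k[aG_K;\,a\ge\tau]\le n^C\,\mathbb E_1\big[g(\max\{a,\tau\})\big].\qquad∎$$

## VI. Asymptotics at Fixed NLD

**Proposition 8.** *If $\Lambda$ is weakly optimal and $b\le\min\{r_{\rm eff}^2,(2-8\eta)n\}$, then $P_e\le e^{C\log^6n}\bar F(b)$.*

*Proof.* If $b\le n$, then $\bar F(b)\ge c$ and the claim is trivial. So we may assume (H).

By Lemma 2, Proposition 7 applies to $g_0$ with $\beta=C_1\log n/n$. Hence
$$\mathbb E_1[g_0]\le n^C\,\mathbb E_1[g_0(\max\{a,\tau\})],\qquad\tau=b-C_1C_2\log^6n .$$
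Let $\tau'=\tau-C_3\log n$. For $a\le\tau'$ we have $g_0(\tau)\le n^{-C_3/2}g_0(a)$. If $C_3$ is large, these values of $a$ contribute at most $\frac12\mathbb E_1[g_0]$ to the right side. Therefore $\mathbb E_1[g_0;\,a>\tau']\ge n^{-C}\mathbb E_1[g_0]$, and Lemma 2(4) gives
$$\Pr\nolimits_\partial\{a>\tau'\}\ge n^{-C}.$$

If $\tau'<n$, then again $\bar F(b)\ge c$. If $\tau'\ge n$, then Lemma 2(2) and (2) give
$$P_e\le n^Cm(\tau')\le n^Ce^{(b-\tau')/2}\bar F(b).\qquad∎$$

*Proof of Theorem 1.* Let $b$ be the squared effective radius at NLD $\max\{\delta,\delta_{cr}+\eta\}$. Then $b\le r_{\rm eff}^2$, and $b\le(2e^{-2\eta}+o(1))n$ by (1). Apply Proposition 8 with a sufficiently small parameter in place of $\eta$. ∎

Two notes on this result:

- Only weak optimality was used. A critical lattice that violates the bound therefore has a direction of strictly negative curvature for $P_e$. This applies to $\mathbb Z^n$, for example.
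- Bad local optima do exist at very low noise. Fix $n$ and take $\Lambda=A_n$, which is critical because its automorphism group acts irreducibly. As $\sigma\to0$, the measure $\Pr_\partial$ concentrates at the midpoints of the minimal vectors, where the numerator of $p_A''(0)$ in Lemma 1 equals $-4\alpha^2$. Since $A_n$ is perfect [3], the second variation is negative definite for small $\sigma$. Thus $A_n$ is then locally optimal, although denser packings eventually have far smaller error probability.

## VII. Asymptotics at Fixed Error Probability

In this section $\eta=1/16$ and $|b-n|\le\kappa\sqrt n$ for a fixed $\kappa$.

### A. A Key Lemma

**Lemma 9.** *Under (H),*
$$\Pr\nolimits_\partial\{q>\tfrac12\}\le C\,\frac{\log n}n,\qquad\Pr\nolimits_\partial\{a\le b-z\}\le C\,\frac{\log^6n}z\quad(0<z\le2\sqrt n).$$

*Proof.* By Lemma 2(4), $\mathbb E_1[ag_0q]\le0$ and $\mathbb E_1[ag_0]\le3n\,\mathbb E_1[e^{-a/2}]$.

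For $g=g_0$ and $c_1n\le a\le a_1$, the definition of $G_2$ gives $N_1\ge ce^{-a/2}$. Proposition 5 and Lemma 2(2) then give the first claim.

For the second claim we may assume $z\ge2C_1C_2\log^6n$. Put $a_0=b-z$ and split the weight as
$$g_-=\tfrac12g_0\min\{1,(a_0/a)^{\eta n}\},\qquad g_+=g_0-g_- .$$
Both parts are admissible. Indeed, for $a\ge a_0$ the function $-\log g_0$ has derivative between $n/4$ and $(1-2\eta)n$ with respect to $\log a$, and the extra factors change this derivative by at most $\eta n$. The extra factor in $g_+$ is increasing. Also $-g_-'\le g_-$.

Proposition 5 applied to $g_+$ gives
$$\mathbb E_1[ag_-q]\le-\mathbb E_1[ag_+q]\le C\,\frac{\log n}n\,\mathbb E_1[ag_0].$$
Choose $\beta$ so that $C_2n\beta\log^5n=z/2$. There are two cases.

- If $\mathbb E_1[ag_-q]>\beta\,\mathbb E_1[ag_-]$, the last display gives $\mathbb E_1[ag_-]\le C\frac{\log^6n}z\,\mathbb E_1[ag_0]$.
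- Otherwise, Proposition 7 applies to $g_-$ with $\tau=b-z/2$. We have $g_-(\max\{a,\tau\})\le(a_0/\tau)^{\eta n}g_0(a)\le e^{-cz}g_0(a)$. So $\mathbb E_1[ag_-]\le n^Ce^{-cz}\,\mathbb E_1[ag_0]$, which is a stronger bound.

Since $ag_-\ge\frac12c_1ne^{-a/2}$ for $c_1n\le a\le a_0$, the claim follows from Lemma 2(2). ∎

### B. Comparison with the Sphere Bound

**Proposition 10.** *If $\Lambda$ is weakly optimal, $b\le r_{\rm eff}^2$ and $|b-n|\le\kappa\sqrt n$, then*
$$P_e\le\bar F(b)+C\,\frac{\log^7n}{\sqrt n}.$$

*Proof.* We may assume (H). Put $\tau_0=b-\sqrt n$ and
$$p=\Pr\{Z\notin\mathcal V\mid\|Z\|^2\le\tau_0\}.$$
We first show that $p$ is small. The conditioning event has probability at least $c$, so (T2) and (3) give
$$\min\{p,1-p\}\le CM\,\mathbb E_\partial[\ell^{-1};\,a\le\tau_0].$$
We always have $\ell\ge c$. When $q\le\frac12$ and $a\ge c_1n$, we have $\ell^2=2a(1-q)\ge c_1n$. By Lemmas 9 and 2(2), the last expectation is at most $C\log^6n/n$.

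Lemma 9 also gives $\Pr_\partial\{a\ge\tau_0\}\ge\frac12$. Hence
$$M\le C\sqrt n\,\Pr\nolimits_\theta\{a\ge\tau_0\}\le C\sqrt n\,(1-p).$$
So $\min\{p,1-p\}\le C(1-p)\log^6n/\sqrt n<1-p$. The minimum is therefore $p$, and $p\le C\log^6n/\sqrt n$.

The norm of $Z$ is independent of its direction, and $\Pr\{b-2\sqrt n<\|Z\|^2\le\tau_0\}\ge c$. Consequently $\Pr_\theta\{a\le b-2\sqrt n\}\le Cp$.

On $[b-2\sqrt n,b]$ we have $f\le C/\sqrt n$ and $m\ge c\sqrt n\ge cM$. Therefore
$$P_e-\bar F(b)=\mathbb E_\theta[\bar F(a)-\bar F(b)]\le Cp+\frac C{\sqrt n}\int_0^{2\sqrt n}\Pr\nolimits_\partial\{a\le b-z\}\,dz .$$
By Lemma 9, the integral is at most $C\log^7n$. ∎

### C. Proof of Theorem 2

Choose $\kappa$ so that $\bar F(n-\kappa\sqrt n)>\varepsilon$ and $\bar F(n+\kappa\sqrt n)<\varepsilon/2$ for large $n$. The sphere bound gives $r_{\rm eff}^2\ge n-\kappa\sqrt n$. If $r_{\rm eff}^2\ge n+\kappa\sqrt n$, then Proposition 10 with $b=n+\kappa\sqrt n$ contradicts $P_e=\varepsilon$.

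We may therefore take $b=r_{\rm eff}^2$ in Proposition 10, and obtain
$$\varepsilon-C\,\frac{\log^7n}{\sqrt n}\le\bar F(r_{\rm eff}^2)\le\varepsilon .$$
By the Berry–Esseen theorem, $r_{\rm eff}^2=n+\sqrt{2n}\,Q^{-1}(\varepsilon)+O(\log^7n)$. The theorem follows from (1). ∎

## VIII. Volume-to-Noise Ratio

The volume-to-noise ratio (VNR) of a lattice at error probability $\varepsilon$ is
$$\mu(\Lambda,\varepsilon)=\frac{(\det\Lambda)^{2/n}}{2\pi e\,\sigma^2(\varepsilon)},$$
where $\sigma^2(\varepsilon)$ is the noise variance at which $P_e=\varepsilon$ [2]. It depends only on the shape of the lattice.

**Corollary 11.** *Fix $0<\varepsilon<1$. Every local minimum $\Lambda$ of $\mu(\cdot,\varepsilon)$ among $n$-dimensional lattices satisfies*
$$\mu(\Lambda,\varepsilon)=1+\sqrt{\frac2n}\,Q^{-1}(\varepsilon)+O\!\left(\frac{\log^7n}n\right).$$

*Proof.* The error probability increases with the noise variance. Hence $\Lambda$ is locally optimal at noise level $\sigma^2(\varepsilon)$. Now apply Theorem 2 and the relation $\mu=e^{2(\delta^*-\delta)}$. ∎

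The minimal VNR over all ICs has the same expansion [2]. So the VNR of every local optimum is within $O(\log^7n/n)$ of the global optimum.

## IX. Summary

Above the critical NLD, two local conditions make a lattice good for the Gaussian channel: the gradient of its error probability vanishes, and the Laplacian is nonnegative. Every such lattice attains the capacity, the error exponent and the dispersion. The proof uses no average over an ensemble of lattices.

Several questions remain open. Our polylogarithmic losses are too large to decide whether all local optima attain the exact prefactor and the $\frac1{2n}\log n$ term found in [2]. Below $\delta_{cr}$ we obtain only the exponent at $\delta_{cr}$, not the random coding exponent. Finally, the results concern the optimization landscape. They do not provide an efficient decoder, or an efficient way to evaluate $P_e$.

## Appendix A. Proof of Lemma 1

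Put $Q_t=e^{tA}$, which has determinant $1$. Then
$$p_A(t)=(2\pi)^{-n/2}\int_{\mathbb R^n/\Lambda}\max_{\lambda\in\Lambda}e^{-(y-\lambda)^TQ_t(y-\lambda)/2}\,dy .$$
The maximizer is unique almost everywhere, so
$$p_A'(t)=-\tfrac12(2\pi)^{-n/2}\int_{\mathcal V_t}u^TAQ_tu\;e^{-u^TQ_tu/2}\,du,$$
where $\mathcal V_t$ is the Voronoi cell in the metric $Q_t$.

Translation by $-\lambda$ maps $F_\lambda$ onto $F_{-\lambda}$ and exchanges $u$ with $u'$. We may therefore symmetrize any sum of facet integrals under this exchange.

Since $A$ is traceless, $\operatorname{div}(\varphi Au)=-\alpha\varphi$. Hence
$$p_A'(0)=\frac12\sum_\lambda\int_{F_\lambda}\frac{\lambda^TAu}\ell\,\varphi=\frac14\sum_\lambda\int_{F_\lambda}\frac{\lambda^TA\lambda}\ell\,\varphi .$$

For small $t$, the polytope $\mathcal V_t$ is cut out by finitely many distinct hyperplanes that move smoothly. At $t=0$, the outward velocity of $F_\lambda$ is $-(\alpha-\alpha')/(2\ell)$. Differentiating again gives
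$$p_A''(0)=\frac14\int_{\mathcal V}(\alpha^2-2u^TA^2u)\,\varphi+\frac14\sum_\lambda\int_{F_\lambda}\frac{\alpha(\alpha-\alpha')}\ell\,\varphi .$$
The first integrand is $-\operatorname{div}(\alpha\varphi Au)$, and $\lambda^TAu=\alpha-\alpha_\times$. Therefore
$$p_A''(0)=\frac14\sum_\lambda\int_{F_\lambda}\frac{\alpha(\alpha_\times-\alpha')}\ell\,\varphi .$$
Symmetrizing and using (3) gives the stated formula.

For an orthonormal basis of the symmetric traceless matrices,
$$\sum_A(x^TAy)(z^TAw)=\frac{\langle x,z\rangle\langle y,w\rangle+\langle x,w\rangle\langle y,z\rangle}2-\frac{\langle x,y\rangle\langle z,w\rangle}n .$$
Hence $\sum_A\alpha_\times\alpha=\sum_A\alpha_\times\alpha'=a^2q(1-\frac1n)$ and $\sum_A\alpha\alpha'=a^2(q^2-\frac1n)$. The numerator of $p_A''(0)$ therefore sums to $2a^2(1-q)(q+\frac1n)$. Dividing by $\ell^2=2a(1-q)$ gives (4). ∎

## Appendix B. Proof of Lemma 3

On $S^*$, the quantity $a$ equals $\|x-o\|^2$ plus a constant. So the vector field $G(a)(x-o)$ on $S^*$ has divergence $(n-k)(G-Nd)$.

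The facets of $S^*$ are the faces $T^*$, where $T\supset S$ is a Delaunay $(k+1)$-simplex. Let $v_i$ be the vertex of $T$ that is not in $S$. Let $s_i$ be the corresponding barycentric coordinate of the circumcenter of $T$. The $s_i$ sum to $1$, but they may be negative.

The outer normal of $S^*$ along $T^*$ is the unit vector in the direction of the altitude of $T$ from $S$ to $v_i$. The component of $x-o$ along this normal is $s_i$ times the length of the altitude, that is,
$$(k+1)\,s_i\,\frac{\operatorname{vol}_{k+1}(T)}{\operatorname{vol}_k(S)} .$$
Apply the divergence theorem, sum over $S$, and use $(k+1)\binom n{k+1}=(n-k)\binom nk$. For any translation-invariant function $w$ of a simplex, this gives
$$\mathbb E_k[w(S)(G-Nd)]=\mathbb E_{k+1}\Big[G\sum_is_i\,w(T\setminus v_i)\Big].$$
The choice $w=1$ gives (7).

For (8), let $w$ be half the mean squared edge length, so that $w=a(1-q)$. Place the circumcenter of $T$ at the origin, and let $R$ be its circumradius and $\bar v$ its centroid. Then $\sum_is_iv_i=0$, and
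$$w(T)=\frac{k+2}{k+1}\big(R^2-\|\bar v\|^2\big),\qquad w(T\setminus v_i)=\frac{(k+1)^2R^2-\|(k+2)\bar v-v_i\|^2}{k(k+1)} .$$
It follows that
$$\sum_is_i\,w(T\setminus v_i)=\frac{k(k+2)R^2-(k+2)^2\|\bar v\|^2}{k(k+1)}=w(T)-\gamma_{k+1}\|\bar v\|^2 .$$
Since $\|\bar v\|^2=aD$, this proves (8). ∎

## Appendix C. Proof of Lemma 6

Write $h$ for differential entropy, and let $Z$ be independent of $X$. By de Bruijn's identity, and because convolution decreases Fisher information,
$$h(X+\sqrt sZ)-h(X)\le sI/2\qquad(s>0).\tag{14}$$

Let $U\in\mathcal V$ be the representative of $X$, and put
$$J=\frac n2\log(2\pi ev)-h(X).$$
The divergence of the law of $U$ from $\mathcal N(0,vI_n)$ is at most $J$. Let $W$ be a subspace of dimension $r$, and let $U_W$ be the projection of $U$ onto $W$. The variational formula for divergence, applied to $\|U_W\|^2/(4v)$, gives
$$\mathbb E\|U_W\|^2\le4v\big(J+\tfrac r2\log2\big)\le12(J+r).\tag{15}$$

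*Choice of the subspace.* Put $s=12e^4\log n$ and $B=t_n\sqrt{2\pi s}$. Following the use of the canonical filtration in [9], let $L\subset\Lambda^*$ minimize $B^{\operatorname{rank}L}\det L$ over all sublattices, with $\det\{0\}=1$. Let $W$ be the span of $L$ and $r$ its rank. The projection $\Gamma$ of $\Lambda$ onto $W$ is the dual of $L$ in $W$.

Minimality has two consequences.

- Every sublattice of rank $j$ of the projection of $\Lambda^*$ onto $W^\perp$ has determinant at least $B^{-j}$. To see this, compare $L$ with the preimage of that sublattice in $\Lambda^*$.
- Every sublattice $\Gamma'\subset\Gamma$ of rank $j$ has determinant at least $B^j$. To see this, assume that $\Gamma'=\Gamma\cap\operatorname{span}\Gamma'$ and compare $L$ with $L\cap\Gamma'^\perp$, whose determinant is $\det L\cdot\det\Gamma'$.

*A bound on $r$.* By (T4), $\sum_{y\in\Gamma}e^{-\|y\|^2/2s}\le3/2$. A periodized Gaussian density is largest at the origin. So the density of $\sqrt sZ_W$ modulo $\Gamma$ is at most $\frac32(2\pi s)^{-r/2}$.

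Let $X_W$ be the image of $X$ in $W/\Gamma$. Then
$$h(X_W+\sqrt sZ_W)\ge\tfrac r2\log(2\pi s)-\log\tfrac32 .$$
The left side of (14) is the mutual information between $Z$ and $X+\sqrt sZ$. By data processing, (14) also holds for $X_W$ and $Z_W$. Moreover, with $s_0=s/e^4$,
$$h(X_W)\le h(U_W)\le\frac r2\log(2\pi s_0)+\frac{\mathbb E\|U_W\|^2}{2s_0}.$$
Combining these bounds with (15) gives $2r\le1+sI/2+(J+r)/(2\log n)$. Hence
$$r\le1+sI+\frac J{2\log n}.\tag{16}$$

*Smoothing the whole torus.* Put $s'=t_n^4s$, so that $2\pi^2s'=\pi t_n^2B^2$. A shifted Gaussian sum over $L$ is at most the centered sum. So the first consequence of minimality and (T4) give
$$\sum_{w\in\Lambda^*}e^{-2\pi^2s'\|w\|^2}\le\frac32\sum_{w\in L}e^{-2\pi^2s'\|w\|^2}\le\frac32\,n^{2r}.$$
The last step holds because $L$ has minimum distance at least $1/n$, and so has at most $(3nj)^r$ points of norm at most $j$ for each $j\ge1$.

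By Poisson summation, the density of $\sqrt{s'}Z$ modulo $\Lambda$ is at most $\frac32n^{2r}/\det\Lambda$. Using (14) and then (16),
$$\log\det\Lambda\le h(X)+\frac{s'I}2+2r\log n+1\le h(X)+J+CI\log^5n .$$
Since $h(X)+J=\frac n2\log(2\pi ev)$, the lemma follows. ∎
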